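\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{fullpage}

\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathcal{E}}
\newcommand\calI{\mathcal{I}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{con}{Condition}
\numberwithin{equation}{section}

\begin{document}

\title[A short proof of the bilinear restriction estimate]{A short proof of the optimal bilinear restriction estimate for general hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bilinear restriction estimate $L^2\times L^2\to L^p(\R^{n+1})$, $p>\frac{n+3}{n+1}$, is known for general hypersurfaces under a transversality condition and a condition on the shape operators. We give a short proof which uses neither wave packets nor induction on scales. Its ingredients are Plancherel's theorem, H\"ormander's $L^2$ bound for oscillatory integrals, the Riesz--Thorin theorem and one application of the Cotlar--Stein lemma. The same proof gives the end-point $p=\frac{n+3}{n+1}$.
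\end{abstract}

\maketitle

\section{Introduction}

Let $S\subset\R^{n+1}$, $n\geq2$, be a compact piece of a smooth hypersurface with surface measure $d\sigma$, and write $\widehat{fd\sigma}(z)=\int_S e^{iz\cdot\zeta}f(\zeta)\,d\sigma(\zeta)$. If $S$ has non-zero Gaussian curvature, the Tomas--Stein theorem \cite{To,St} states that
\[
\|\widehat{fd\sigma}\|_{L^r(\R^{n+1})}\leq C\|f\|_{L^2(S,d\sigma)},\qquad r\geq\tfrac{2(n+2)}n .
\]
Its proof is a brief $TT^*$ argument. The subject of this paper is the bilinear restriction estimate
\begin{equation}\label{BRE}
\|\widehat{f_1d\sigma_1}\cdot\widehat{f_2d\sigma_2}\|_{L^p(\R^{n+1})}\leq C\|f_1\|_{L^2(S_1,d\sigma_1)}\|f_2\|_{L^2(S_2,d\sigma_2)}
\end{equation}
for two transversal hypersurfaces. Klainerman and Machedon conjectured that for cones and paraboloids it holds when
\[
p\geq p_0:=\frac{n+3}{n+1},
\]
and the examples in \cite{FoKl} show that it fails for smaller $p$.

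The range $p>p_0$ was obtained by Wolff \cite{Wo} for the cone and by Tao \cite{Tao-BP} for the paraboloid. Surfaces with curvatures of different signs were treated by Lee \cite{Lee} and Vargas \cite{Va}, and general surfaces by Lee and Vargas \cite{LeeVa} and by Bejenaru \cite{Be}, who expressed the curvature hypothesis through the shape operator. Candy \cite{Ca} extended these results to mixed norms and to phases at different scales.

The end-point $p=p_0$ is due to Tao \cite{Tao-BW} for the cone. For the elliptic paraboloid it is the subject of the papers of J.~Lee \cite{JLee} and Yang \cite{Ya}. It was left open in \cite{Be}, and we have not found it in the literature for general surfaces.

All these proofs descend from Wolff's. The waves are decomposed into packets adapted to a cube of size $R$, the interactions of the packets are controlled through the geometry of cones of normals, and one inducts on $R$. The bookkeeping is done either by pigeonholing, followed by the removal of an $R^\epsilon$ loss, or by the wave tables of \cite{Tao-BW}. A different approach to multilinear estimates with an $R^\epsilon$ loss, based on tensor powers and traces, is proposed by Tacy \cite{Tacy}. Our aim is to show that \eqref{BRE} has a proof of about the same length as the Tomas--Stein theorem, and with similar tools.

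We work in the setting of \cite{Be}. For $j=1,2$ let $\tilde S_j=\{(\xi,\varphi_j(\xi)):\xi\in\tilde D_j\}$, where $\tilde D_j\subset\R^n$ is bounded and open and $\varphi_j$ is smooth and real valued. The notation $S_j\Subset\tilde S_j$ means that $S_j$ is the part of $\tilde S_j$ above a set $D_j$ whose closure lies in $\tilde D_j$. Let $N_j=(-\nabla\varphi_j,1)/|(-\nabla\varphi_j,1)|$ be the unit normal and $S_{N_j(\zeta)}=-dN_j(\zeta)$ the shape operator, which acts on $T_\zeta\tilde S_j$. For $h\in\R^{n+1}$ put
\[
C_1(h)=\tilde S_1\cap(h-\tilde S_2),\qquad C_2(h)=\tilde S_2\cap(h-\tilde S_1).
\]
The area spanned by two vectors is denoted by $|u\wedge v|$, and the volume spanned by three by $\vol(u,v,w)$.

\begin{con}[transversality]
For all $\zeta_1\in\tilde S_1$ and $\zeta_2\in\tilde S_2$,
\[
|N_1(\zeta_1)\wedge N_2(\zeta_2)|\ges1 .
\]
\end{con}

\begin{con}[curvature]
For each $j=1,2$ at least one of the following bounds is valid, uniformly in $h$. Either
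\begin{equation}\label{C2a}
\vol\big(N_j(\zeta)-N_j(\zeta'),N_1(\zeta_1),N_2(\zeta_2)\big)\ges|\zeta-\zeta'|
\end{equation}
for all $\zeta,\zeta'\in C_j(h)$, $\zeta_1\in\tilde S_1$, $\zeta_2\in\tilde S_2$, or
\begin{equation}\label{C2b}
|S_{N_j(\zeta)}v\wedge\nu|\ges|v||\nu|
\end{equation}
for all $\zeta\in C_j(h)$, $v\in T_\zeta C_j(h)$ and all $\nu\in T_\zeta\tilde S_j$ orthogonal to $T_\zeta C_j(h)$.
\end{con}

As in \cite{Be}, these conditions are called {\bf C1} and {\bf C2}.

\begin{theo}\label{mainT}
Let $\tilde S_1,\tilde S_2$ satisfy {\bf C1} and {\bf C2}, and let $S_1\Subset\tilde S_1$, $S_2\Subset\tilde S_2$. Then \eqref{BRE} holds for every $p$ with $\frac{n+3}{n+1}\leq p\leq\infty$.
\end{theo}

The case $p_0<p\leq2$ is \cite[Theorem 1.1]{Be}. The constant depends only on $\tilde S_1,\tilde S_2$ and, as in the proof given there, on the margins $\dist(D_j,\tilde D_j^c)$. The argument has three main features.

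{\bf Operators instead of wave packets.} By duality, \eqref{BRE} is a bound for the norm of $T_F=\E_1^*F\E_2$ on $L^2$, where $\E_1,\E_2$ are the two extension operators and $F\in L^{p'}$ acts by multiplication. This point of view is familiar from the linear theory, see for instance \cite{FrSa}. We decompose only $F$, by sharp cut-offs in the time variable. The waves are left intact, so there are no tails to estimate and no frequency supports to track.

{\bf A single oscillatory integral.} Suppose that $F$ and $G$ live in time intervals of length at most $R$ which are about $R$ apart. We show that
\[
\|T_F^*T_G\|+\|T_FT_G^*\|\les R^{-\frac{n-1}2}\|F\|_{L^2}\|G\|_{L^2}.
\]
The main step is to regroup the four functions in $\la T_Fg,T_Gg'\ra$ crosswise, $F$ with $g'$ and $G$ with $g$. What remains is an oscillatory integral operator on $\R^{n+1}$, and {\bf C1}, {\bf C2} say that its phase is non-degenerate. This estimate takes the place of the table estimates of \cite{Tao-BW} and \cite[Proposition 5.1]{Be}. There the packets of one wave are weighted by the mass of the other wave in a distant cube, and this suggested the regrouping. Interpolating bounds for the separated pieces of a $TT^*$ form, as we do next, goes back to Tomas \cite{To} and to Keel and Tao \cite{KeTa}.

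{\bf Small mass instead of small scale.} We cut the time axis into intervals which carry a small share of the norm of $F$, a device borrowed from Christ and Kiselev \cite{ChKi}. The Cotlar--Stein lemma then bounds the best constant by half of itself plus a fixed quantity. Nothing is iterated, and this is why the end-point requires no extra work.

The rest of this section translates {\bf C1} and {\bf C2} into a determinant condition, lists some examples and fixes notation. Section \ref{RP} reduces Theorem \ref{mainT} to Proposition \ref{keyP}. Section \ref{SG} contains the oscillatory integral estimate, and Section \ref{SP} the proof of Proposition \ref{keyP}. The lemmas of H\"ormander and of Cotlar and Stein are recalled with their proofs.

\subsection{The geometric conditions as a determinant}\label{GC}

Let $H\varphi$ denote the Hessian of $\varphi$. For $\{j,k\}=\{1,2\}$, $\xi\in\tilde D_j$ and $\eta,\eta'\in\tilde D_k$ define
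\[
\Delta_j(\xi;\eta,\eta')=\det\begin{pmatrix}0&(\nabla\varphi_j(\xi)-\nabla\varphi_k(\eta))^T\\ \nabla\varphi_j(\xi)-\nabla\varphi_k(\eta')&H\varphi_j(\xi)\end{pmatrix}.
\]
The hypotheses enter the proof only through the next lemma. Closely related reformulations of {\bf C2} appear in \cite{Be,Ca}.

\begin{lema}\label{LG}
If {\bf C1} and {\bf C2} hold, then
\begin{equation}\label{det}
\Delta_j(\xi;\eta,\eta)\neq0\qquad\text{for all }\xi\in\tilde D_j,\ \eta\in\tilde D_k,\ \{j,k\}=\{1,2\}.
\end{equation}
\end{lema}

\begin{proof}
By symmetry take $j=1$. Put $\zeta_1=(\xi,\varphi_1(\xi))$, $\zeta_2=(\eta,\varphi_2(\eta))$, $h=\zeta_1+\zeta_2$ and $w=\nabla\varphi_1(\xi)-\nabla\varphi_2(\eta)$. By {\bf C1}, $w\ne0$ and $C_1(h)$ is a submanifold whose tangent space at $\zeta_1$ is
\[
V=\{N_1(\zeta_1),N_2(\zeta_2)\}^\perp=\{\tilde y: y\in w^\perp\},\qquad\text{where }\tilde y=(y,\nabla\varphi_1(\xi)\cdot y).
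\]
Let $\Pi$ be the orthogonal projection onto $V$, write $S=S_{N_1(\zeta_1)}$, and let $v\in V$. If \eqref{C2b} holds, we take $|\nu|=1$ and get $|\Pi Sv|=|Sv\wedge\nu|\ges|v|$. If \eqref{C2a} holds, we take $\zeta=\zeta_1$ and let $\zeta'\to\zeta_1$ along a curve in $C_1(h)$ with velocity $v$. This gives
\[
|\Pi Sv|\geq\vol(Sv,N_1(\zeta_1),N_2(\zeta_2))\ges|v| .
\]
In both cases the form $\la Sv,v'\ra$ is non-degenerate on $V$. Since
\[
\la S\tilde y,\tilde y'\ra=(1+|\nabla\varphi_1(\xi)|^2)^{-\frac12}\la H\varphi_1(\xi)y,y'\ra,
\]
the form $H\varphi_1(\xi)$ is non-degenerate on $w^\perp$. Now suppose that $(c,y)$ is in the kernel of the matrix defining $\Delta_1(\xi;\eta,\eta)$. Then $y\in w^\perp$ and $H\varphi_1(\xi)y=-cw$. Hence $y=0$, and then $c=0$.
\end{proof}

\subsection{Some cases covered by Theorem \ref{mainT}}

Let $w=\nabla\varphi_j(\xi)-\nabla\varphi_k(\eta)$. When $H=H\varphi_j(\xi)$ is invertible, \eqref{det} reads $\la H^{-1}w,w\ra\neq0$, which is the type of hypothesis used in \cite{Lee,Va}. When $H$ is definite, as for the elliptic paraboloid or the sphere, it reduces to $w\neq0$. For two angularly separated pieces of the cone $\tau=|\xi|$, the Hessian is semi-definite with kernel $\R\xi$ and $w\cdot\xi\ne0$, so \eqref{det} holds again. Finally, a bound $|\la S_{N_j(\zeta)}v,v\ra|\ges|v|^2$ on $T_\zeta C_j(h)$ implies \eqref{C2b}, which gives \cite[Corollary 1.2]{Be}. In each case the end-point is included.

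\subsection{Notation}

We write $A\les B$ if $A\leq CB$, where $C$ depends only on $n$, the surfaces and the margins. Points of $\R^{n+1}$ are written $(x,t)$, and $\hat F(\xi,t)=\int e^{-ix\cdot\xi}F(x,t)\,dx$. Given a bounded interval $I$, we say that $F$ \emph{lives in} $I$ if it vanishes outside $\R^n\times I$. A norm without subscript is the operator norm on $L^2(\R^n)$. Throughout,
\[
q=p_0'=\frac{n+3}2,\qquad\gamma=\frac{n-1}{n+3}>0 .
\]

\section{Restating the problem}\label{RP}

\subsection{Localization and free waves}

Enlarging $D_j$, we may assume that it is the compact set of points at distance at least $M$ from $\tilde D_j^c$, where $M$ is the smaller margin. By Lemma \ref{LG} and uniform continuity there is $\delta\in(0,M/2)$ such that any two open balls $B_1,B_2$ of radius $\delta$, centered in $D_1,D_2$ respectively, satisfy
\begin{equation}\label{detloc}
\Delta_j(\xi;\eta,\eta')\neq0\qquad\text{for all }\xi\in B_j,\ \eta,\eta'\in B_k,\ \{j,k\}=\{1,2\}.
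\end{equation}
Cover $D_j$ by finitely many concentric half-size balls $\frac12B_j$ and split $f_j$ accordingly. By the triangle inequality it is enough to treat one pair $B_1,B_2$, which we now fix. Choose real functions $a_j\in C_c^\infty(B_j)$ equal to $1$ on $\frac12B_j$, and define the free waves
\[
\E_jf(x,t)=\int_{\R^n}e^{i(x\cdot\xi+t\varphi_j(\xi))}a_j(\xi)f(\xi)\,d\xi .
\]
After absorbing the density of $d\sigma_j$ into the data, we have to prove
\begin{equation}\label{mainEW}
\|\E_1f\cdot\E_2g\|_{L^p(\R^{n+1})}\les\|f\|_{L^2}\|g\|_{L^2}.
\end{equation}
By Plancherel and Cauchy--Schwarz, the $L^2(\R^n)$ and $L^\infty(\R^n)$ norms of $\E_jf(\cdot,t)$ are $\les\|f\|_{L^2}$. Therefore
\begin{equation}\label{fixed}
\sup_t\|(\E_1f\cdot\E_2g)(\cdot,t)\|_{L^r(\R^n)}\les\|f\|_{L^2}\|g\|_{L^2},\qquad1\leq r\leq\infty .
\end{equation}
In particular \eqref{mainEW} holds for $p=\infty$, so by H\"older's inequality it suffices to prove it for $p=p_0$.

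\subsection{The dual operators}

For $F\in L^r(\R^{n+1})$ living in an interval $I$, define $T_F=\E_1^*F\E_2$ on $L^2(\R^n)$ by
\[
\la T_Fg,f\ra=\int_{\R^{n+1}}F\cdot\E_2g\cdot\overline{\E_1f}\,dxdt .
\]
From \eqref{fixed} and H\"older's inequality we get the trivial bound
\begin{equation}\label{triv}
\|T_F\|\les|I|^{1-\frac1r}\|F\|_{L^r},\qquad1\leq r\leq\infty .
\end{equation}

\begin{defin}
For $L>0$, let $A(L)$ be the smallest constant such that
\[
\|T_F\|\leq A(L)\|F\|_{L^q}
\]
for all $F\in L^q(\R^{n+1})$ living in $[-L,L]$.
\end{defin}

By \eqref{triv}, $A(L)$ is finite. By duality it is the best constant in \eqref{mainEW} for $p=p_0$, when the norm on the left is taken over $\R^n\times[-L,L]$.

\begin{prop}\label{keyP}
There is a constant $C$ such that, for all $L>0$ and all integers $K\geq1$,
\begin{equation}\label{ALK}
A(L)\leq3K^{-\frac1q}A(L)+CK .
\end{equation}
\end{prop}

Theorem \ref{mainT} follows at once. Fix an integer $K\geq6^q$. Since $A(L)$ is finite, \eqref{ALK} gives $A(L)\leq2CK$, and letting $L\to\infty$ we obtain \eqref{mainEW} for $p=p_0$.

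\section{Estimates across a gap in time}\label{SG}

We begin with H\"ormander's theorem \cite{Ho}, see also \cite[Chapter IX]{St}. We need it uniformly in a parameter $m$, so we include the standard proof.

\begin{lema}\label{LH}
Let $\Phi(X,Y,m)$ be real and smooth on an open set $\Omega\subset\R^d\times\R^d\times\R^n$, with $\det\partial_X\partial_Y\Phi\neq0$ on $\Omega$, and let $b\in C_c^\infty(\Omega)$. Then for all $R>0$, $m\in\R^n$ and $P,Q\in L^2(\R^d)$,
\[
\Big|\iint e^{iR\Phi(X,Y,m)}b(X,Y,m)P(X)Q(Y)\,dXdY\Big|\leq C(\Phi,b)R^{-\frac d2}\|P\|_{L^2}\|Q\|_{L^2}.
\]
\end{lema}

\begin{proof}
By a finite partition of unity we may assume that $b$ is supported in a ball whose closure lies in $\Omega$ and on which $\partial_X\partial_Y\Phi$ is close to a fixed invertible matrix. On this ball the function $\Psi=\Phi(X,Y,m)-\Phi(X',Y,m)$ satisfies
\[
|\nabla_Y\Psi|\geq c|X-X'|,\qquad|\partial_Y^\alpha\Psi|\leq C_\alpha|X-X'| .
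\]
Let $U$ be the operator with kernel $e^{iR\Phi}b$, for fixed $m$. The kernel of $UU^*$ is
\[
\int e^{iR\Psi}b(X,Y,m)\overline{b(X',Y,m)}\,dY,
\]
and $d+1$ integrations by parts bound it by $C(1+R|X-X'|)^{-d-1}$, uniformly in $m$. By Schur's test, $UU^*$ has norm at most $CR^{-d}$.
\end{proof}

The next estimate is the only place where the geometry of the surfaces is used.

\begin{prop}\label{PL2}
Let $R>0$ and let $I,J$ be subintervals of an interval of length $R$, with $\dist(I,J)\geq R/5$. If $F,G\in L^2(\R^{n+1})$ live in $I,J$ respectively, then
\begin{equation}\label{L2}
\|T_F^*T_G\|+\|T_FT_G^*\|\les R^{-\frac{n-1}2}\|F\|_{L^2}\|G\|_{L^2}.
\end{equation}
\end{prop}

\begin{proof}
We have $T_F^*=\E_2^*\bar F\E_1$, and \eqref{detloc} is symmetric in the two surfaces. So it suffices to estimate $T_F^*T_G$, that is, to bound $\la T_Fg,T_Gg'\ra$ for $\|g\|_{L^2}=\|g'\|_{L^2}=1$. Translating $F$ by $t_0$ in time replaces $T_F$ by $e^{-it_0\varphi_1}T_Fe^{it_0\varphi_2}$, so we may assume that $I,J\subset[0,R]$.

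Carrying out the integration in $x$ gives
\[
T_Fg(\xi)=a_1(\xi)\iint e^{it(\varphi_2(\eta)-\varphi_1(\xi))}a_2(\eta)\hat F(\xi-\eta,t)g(\eta)\,d\eta\,dt .
\]
Hence $\la T_Fg,T_Gg'\ra$ is the absolutely convergent integral
\begin{multline*}
\int e^{i[(t'-t)\varphi_1(\xi)+t\varphi_2(\eta)-t'\varphi_2(\eta')]}a_1(\xi)^2a_2(\eta)a_2(\eta')\\
\times\hat F(\xi-\eta,t)\,g(\eta)\,\overline{\hat G(\xi-\eta',t')}\,\overline{g'(\eta')}\,d\xi\,d\eta\,d\eta'\,dt\,dt'.
\end{multline*}
We substitute
\[
\xi=m+\eta+\eta',\qquad t=Rs,\qquad t'=Rs'.
\]
For fixed $m$, the factors $\hat F$ and $g'$ now depend only on $X=(s,\eta')$, while $\hat G$ and $g$ depend only on $Y=(s',\eta)$. Accordingly we set
\[
P_m(X)=\hat F(m+\eta',Rs)\,\overline{g'(\eta')},\qquad Q_m(Y)=\overline{\hat G(m+\eta,Rs')}\,g(\eta).
\]
Integrating first in $m$ and using Plancherel's theorem,
\begin{equation}\label{PQ}
\int\|P_m\|_{L^2}^2\,dm=(2\pi)^nR^{-1}\|F\|_{L^2}^2,\qquad\int\|Q_m\|_{L^2}^2\,dm=(2\pi)^nR^{-1}\|G\|_{L^2}^2 .
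\end{equation}

Fix a smooth function $\chi(s,s')$, compactly supported in $\{s\neq s'\}$, which equals $1$ when $s,s'\in[0,1]$ and $|s-s'|\geq\frac15$. Then $\chi=1$ wherever $P_m(X)Q_m(Y)\ne0$, so
\begin{equation}\label{rep}
\la T_Fg,T_Gg'\ra=R^2\int_{\R^n}\Big(\iint e^{iR\Phi(X,Y,m)}b(X,Y,m)P_m(X)Q_m(Y)\,dXdY\Big)dm,
\end{equation}
where
\begin{align*}
\Phi&=(s'-s)\varphi_1(m+\eta+\eta')+s\varphi_2(\eta)-s'\varphi_2(\eta'),\\
b&=\chi(s,s')\,a_1(m+\eta+\eta')^2a_2(\eta)a_2(\eta').
\end{align*}
Neither $\Phi$ nor $b$ depends on $R,I,J$, and $b$ is compactly supported in
\[
\Omega=\{s\neq s',\ \eta,\eta'\in B_2,\ m+\eta+\eta'\in B_1\}.
\]
With rows indexed by $(s,\eta')$, columns indexed by $(s',\eta)$, and $\xi=m+\eta+\eta'$, we compute
\[
\partial_X\partial_Y\Phi=\begin{pmatrix}0&-(\nabla\varphi_1(\xi)-\nabla\varphi_2(\eta))^T\\ \nabla\varphi_1(\xi)-\nabla\varphi_2(\eta')&(s'-s)H\varphi_1(\xi)\end{pmatrix}.
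\]
The determinant is $-(s'-s)^{n-1}\Delta_1(\xi;\eta,\eta')$, which does not vanish on $\Omega$ by \eqref{detloc}. We apply Lemma \ref{LH} with $d=n+1$ to the inner integral in \eqref{rep}, and then Cauchy--Schwarz in $m$ and \eqref{PQ}:
\[
|\la T_Fg,T_Gg'\ra|\les R^{2-\frac{n+1}2}\int\|P_m\|_{L^2}\|Q_m\|_{L^2}\,dm\les R^{-\frac{n-1}2}\|F\|_{L^2}\|G\|_{L^2}.\qedhere
\]
\end{proof}

Interpolation with the trivial bound gives an estimate which is scale invariant precisely at the exponent $q=\frac{n+3}2$.

\begin{corol}\label{CLq}
Let $I,J$ be intervals with $\dist(I,J)\geq\frac12\max(|I|,|J|)$. If $F,G\in L^q(\R^{n+1})$ live in $I,J$ respectively, then
\begin{equation}\label{Lq}
\|T_F^*T_G\|+\|T_FT_G^*\|\les\Big(\frac{\min(|I|,|J|)}{\max(|I|,|J|)}\Big)^{\gamma}\|F\|_{L^q}\|G\|_{L^q}.
\end{equation}
\end{corol}

\begin{proof}
By symmetry we again consider only $T_F^*T_G$. Let $R=|I|+|J|+\dist(I,J)$, so that $\dist(I,J)\geq R/5$. Fix unit vectors $g,g'\in L^2(\R^n)$. Then
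\[
\la T_Fg,T_Gg'\ra=\int_{\R^n\times J}\bar G\cdot\Lambda F\,dxdt,\qquad\text{where }\Lambda F=\overline{\E_2g'}\cdot\E_1(T_Fg).
\]
Regard $\Lambda$ as a linear map from functions on $\R^n\times I$ to functions on $\R^n\times J$. Its $L^2\to L^2$ norm is $\les R^{-\frac{n-1}2}$ by \eqref{L2}. Its $L^\infty\to L^1$ norm is $\les|I||J|$ by \eqref{triv} with $r=\infty$, applied to $F$ and to $G$. By the Riesz--Thorin theorem its $L^q\to L^{q'}$ norm is
\[
\les(|I||J|)^{1-\frac2q}R^{-\frac{n-1}q}=\Big(\frac{|I||J|}{R^2}\Big)^\gamma .
\]
Since $R\geq\max(|I|,|J|)$, this proves \eqref{Lq}.
\end{proof}

\section{Partition of the time axis and the almost orthogonality argument}\label{SP}

We use the Cotlar--Stein lemma in the following form, see for instance \cite[Chapter VII]{St}.

\begin{lema}\label{LCS}
Let $T_1,\dots,T_N$ be bounded operators on a Hilbert space such that, for every $j$,
\[
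\sum_k\|T_j^*T_k\|^{\frac12}\leq B,\qquad\sum_k\|T_jT_k^*\|^{\frac12}\leq B .
\]
Then $T=\sum_jT_j$ satisfies $\|T\|\leq B$.
\end{lema}

\begin{proof}
Note that $\|T_j\|\leq B$, and expand $(T^*T)^l$. The factors in each term can be grouped in consecutive pairs, starting either from the first factor or from the second. The geometric mean of the two resulting bounds is
\[
\|T_{j_1}^*T_{j_2}\cdots T_{j_{2l-1}}^*T_{j_{2l}}\|\leq B\,\|T_{j_1}^*T_{j_2}\|^{\frac12}\|T_{j_2}T_{j_3}^*\|^{\frac12}\cdots\|T_{j_{2l-1}}^*T_{j_{2l}}\|^{\frac12}.
\]
Summing successively in $j_{2l},\dots,j_1$ gives $\|T\|^{2l}=\|(T^*T)^l\|\leq NB^{2l}$. Take the $2l$-th root and let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{keyP}]
Let $F$ live in $[-L,L]$, with $\|F\|_{L^q}=1$. Choose $-L=t_0<t_1<\dots<t_K=L$ so that
\[
\int_{t_{k-1}}^{t_k}\int_{\R^n}|F|^q\,dxdt=\frac1K,\qquad k=1,\dots,K .
\]
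We take the Whitney decomposition of each $(t_{k-1},t_k)$, that is, we cut it at the points
\[
t_{k-1}+2^{-l}(t_k-t_{k-1})\quad\text{and}\quad t_k-2^{-l}(t_k-t_{k-1}),\qquad l=1,2,\dots
\]
Let $\calI$ be the family of all the closed intervals obtained in this way. They have disjoint interiors and cover $[-L,L]$ except for the points $t_k$. Write $F_I=\mathbf 1_I(t)F$ and $T_I=T_{F_I}$. The construction has three properties.
\begin{enumerate}
\item[(i)] $\|F_I\|_{L^q}\leq K^{-1/q}$, and therefore $\|T_I\|\leq K^{-1/q}A(L)$.
\item[(ii)] Each $I\in\calI$ has one neighbor in $\calI$ on each side, of length at least $|I|/2$. Hence disjoint intervals $I,J\in\calI$ satisfy $\dist(I,J)\geq\frac12\max(|I|,|J|)$.
\item[(iii)] $\calI$ is the union of $2K$ sequences, in each of which the lengths form a geometric progression of ratio $\frac12$.
\end{enumerate}

Fix $I\in\calI$. For the three intervals $J$ which meet $I$ we use (i). For all the others, (ii) allows us to apply Corollary \ref{CLq}. Summing by means of (iii), we get
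\[
\begin{split}
\sum_{J\in\calI}\|T_I^*T_J\|^{\frac12}&\leq3K^{-\frac1q}A(L)+C'\sum_{J\in\calI}\Big(\frac{\min(|I|,|J|)}{\max(|I|,|J|)}\Big)^{\frac\gamma2}\\
&\leq3K^{-\frac1q}A(L)+CK,
\end{split}
\]
with $C$ independent of $F,I,K$ and $L$. The same bound holds for $\sum_J\|T_IT_J^*\|^{\frac12}$. By Lemma \ref{LCS}, every finite partial sum of $\sum_IT_I$ has norm at most $3K^{-1/q}A(L)+CK$.

Finally, $\sum_IF_I$ converges to $F$ in $L^q$, so by \eqref{triv} the partial sums of $\sum_IT_I$ converge to $T_F$ in norm. Thus $\|T_F\|\leq3K^{-1/q}A(L)+CK$, and taking the supremum over $F$ gives \eqref{ALK}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} I.~Bejenaru, \emph{Optimal bilinear restriction estimates for general hypersurfaces and the role of the shape operator}, arXiv:1601.01000.

\bibitem{Ca} T.~Candy, \emph{Multi-scale bilinear restriction estimates for general phases}, arXiv:1707.08944.

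\bibitem{ChKi} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{FoKl} D.~Foschi and S.~Klainerman, \emph{Bilinear space-time estimates for homogeneous wave equations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{33} (2000), 211--274.

\bibitem{FrSa} R.~L. Frank and J.~Sabin, \emph{Restriction theorems for orthonormal functions, Strichartz inequalities, and uniform Sobolev estimates}, Amer. J. Math. \textbf{139} (2017), 1649--1691.

\bibitem{Ho} L.~H\"ormander, \emph{Oscillatory integrals and multipliers on $FL^p$}, Ark. Mat. \textbf{11} (1973), 1--11.

\bibitem{KeTa} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{JLee} J.~Lee, \emph{An endpoint estimate of the bilinear paraboloid restriction operator}, arXiv:2106.15619.

\bibitem{Lee} S.~Lee, \emph{Bilinear restriction estimates for surfaces with curvatures of different signs}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3511--3533.

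\bibitem{LeeVa} S.~Lee and A.~Vargas, \emph{Restriction estimates for some surfaces with vanishing curvatures}, J. Funct. Anal. \textbf{258} (2010), 2884--2909.

\bibitem{St} E.~M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{Tacy} M.~Tacy, \emph{The principle of simultaneous saturation: application to the $k$-linear restriction/extension problem}, arXiv:2501.18655.

\bibitem{Tao-BW} T.~Tao, \emph{Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates}, Math. Z. \textbf{238} (2001), 215--268.

\bibitem{Tao-BP} T.~Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. \textbf{13} (2003), 1359--1384.

\bibitem{To} P.~A. Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975), 477--478.

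\bibitem{Va} A.~Vargas, \emph{Restriction theorems for a surface with negative curvature}, Math. Z. \textbf{249} (2005), 97--111.

\bibitem{Wo} T.~Wolff, \emph{A sharp bilinear cone restriction estimate}, Ann. of Math. (2) \textbf{153} (2001), 661--698.

\bibitem{Ya} J.~U. Yang, \emph{An endline bilinear restriction estimate for paraboloids}, arXiv:2202.13905.

\end{thebibliography}

\end{document}
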